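# Interior local hot spots in convex bodies of dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge3$ we construct a smooth convex body whose first nonconstant Neumann eigenfunction has a nondegenerate interior local maximum. We also construct a centrally symmetric convex body whose first eigenfunction has an interior critical point. This disproves Jerison's monotonicity conjecture in every dimension $d\ge 3$. Convex examples of either kind were previously known only in an unspecified, very large dimension.

## 1. Results

A *convex body* is a bounded open convex set $\Omega\subset\mathbb R^d$. Let $\mu_1$ be its first positive Neumann eigenvalue, and call a corresponding eigenfunction $u$ a *first eigenfunction*.

Rauch's hot spots conjecture, stated for convex bodies by Kawohl [11], says that $u$ attains its extrema only on the boundary. Its *strong form* says that $u$ has no interior critical point. Jerison [8, Conjecture 2.1] conjectured that if $\Omega=-\Omega$, in any dimension, then $u$ is strictly monotone in some direction $a$, so that $a\cdot\nabla u>0$ in $\Omega$.

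The best previous results are as follows.

* In the plane, Jerison and Nadirashvili [9] proved monotonicity for convex domains with two axes of symmetry, and Judge and Mondal [10] proved the strong form for triangles. A recent preprint [14] proves the strong form for all smooth simply connected planar domains.
* In higher dimensions there are positive results for special classes; see Kennedy and Rohleder [12].
* Nonconvex counterexamples go back to Burdzy and Werner [3]. Atar and Burdzy [1] recently found a starlike one in $\mathbb R^3$.
* De Dios Pont [4] found centrally symmetric convex bodies with an interior global maximum for all sufficiently large $d$. His threshold is not computed, and he expects the argument to give a very large one.

To my knowledge, no convex body in any specified dimension was known whose first eigenfunction has even an interior critical point.

**Theorem A.** *For every $d\ge3$ there is a convex body in $\mathbb R^d$, with smooth positively curved boundary, such that $\mu_1$ is simple and a first eigenfunction has a nondegenerate local maximum at an interior point.*

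**Theorem B.** *For every $d\ge3$ there is a centrally symmetric convex body in $\mathbb R^d$, with smooth positively curved boundary, such that $\mu_1$ is simple and the first eigenfunction has an interior critical point. Thus Jerison's conjecture is false for every $d\ge3$.*

Together with [14], Theorem A settles the strong form for smooth convex bodies: it holds exactly when $d\le2$. Our local maximum is not the global maximum, and we do not decide whether the global maximum can be interior in low dimensions.

**Method.** We use a rigidity that resembles one in Band, Cox and Egger [2]. There, a Neumann boundary is made of gradient lines of the eigenfunction. Linearising the flow at a critical point then ties the corners of the boundary to the Hessian. In particular, unless the Hessian is scalar, these lines meet only at angles $0$, $\pi/2$ or $\pi$ [2, Proposition 2.5].

Here, separation of variables shows that on an *acute* edge the transverse Hessian must be scalar, so a single parameter can make it vanish. By integrating along gradient lines inside the boundary, we show that distant convex deformations control the Hessian on such an edge (§3). Once the transverse Hessian vanishes, microscopic convex bends of the faces determine the shape of $u$ (§4). We then choose bends that create an interior maximum (§5).

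## 2. Preliminaries

### 2.1 Standard facts

Eigenfunctions are normalised in $L^2$.

**Continuity.** If convex bodies $\Omega_k$ converge to $\Omega$ in Hausdorff distance, their Neumann eigenvalues converge. If $\mu_1(\Omega)$ is simple, then, with suitable signs, $u_k(X_k)\to u(X)$ whenever $\overline{\Omega}_k\ni X_k\to X$. To see this, pull back by the radial maps $\Omega\to\Omega_k$. These are uniformly bi-Lipschitz, and their differentials tend to the identity almost everywhere. Then use min–max and the De Giorgi estimate.

**Hadamard's formula** [7, Chapter 5]. Let $\mu$ be simple, and deform $\Omega$ by a smooth vector field, near whose support $u$ is smooth up to the boundary. Let $f$ be the normal velocity. The eigenpair depends smoothly on the deformation, and
$$\int_\Omega(\nabla\dot u\cdot\nabla\varphi-\mu\dot u\varphi)=\dot\mu\int_\Omega u\varphi-\int_{\partial\Omega}f\,e(u,\varphi),\qquad e(u,\varphi):=\nabla u\cdot\nabla\varphi-\mu u\varphi. \tag{1}$$
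In particular $\dot\mu=\int_{\partial\Omega} f\,e(u,u)$.

**Boundary values.** A first eigenfunction satisfies $\max_{\partial\Omega}u>0$. Otherwise $u^+\in H^1_0$, and $\mu_1$ would be at least the first Dirichlet eigenvalue. This contradicts the Szegő–Weinberger and Faber–Krahn inequalities.

We say that a function has a *robust maximum* if $\max_{\overline U}u>\max_{\partial U}u$ for some open $U$ compactly contained in its domain. Robust minima are defined likewise. Both persist under locally uniform approximation.

### 2.2 The wedge

Write $X=(x,s,y)\in\mathbb R^3$ and $s+iy=re^{i\theta}$. For $\nu>2$ put
$$\omega=\frac{\pi}{2\nu},\qquad W=\{|\theta|<\omega\}=\{s>|y|\cot\omega\},\qquad W_R=W\cap B_R(0).$$
**All functions on $W$ are even in $x$.** We call them *symmetric* if they are also even in $y$.

Separation of variables gives homogeneous Neumann harmonic functions whose restrictions form an orthogonal basis on $W\cap S^2$. Each is $r^{k\nu}\cos k\nu(\theta+\omega)$ times a homogeneous polynomial of degree $j$ in $(x^2,r^2)$. Its *degree* is $k\nu+2j$, and it is symmetric when $k$ is even. The first three degrees are $0$, $2$ and $\min(\nu,4)$.

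The modes independent of $\theta$ are $Z_n=|X|^nP_n(x/|X|)$ for even $n$, where $P_n$ is the Legendre polynomial. In particular,
$$Z_4=x^4-3x^2r^2+\tfrac38r^4,\qquad Z_6=x^6-\tfrac{15}2x^4r^2+\tfrac{45}8x^2r^4-\tfrac5{16}r^6 .$$
The lowest symmetric mode that depends on $\theta$ is
$$\Psi=r^{2\nu}\cos2\nu\theta .$$
It is positive on the bisecting half-plane and negative on the faces. All other symmetric modes that depend on $\theta$ have degree at least $2\nu+2$.

A Neumann harmonic function $v\in H^1(W_R)$ has an expansion in these modes. It converges uniformly on smaller balls, together with its $x$-derivatives. We write $[v]_Y$ for the coefficient of a mode $Y$.

Solutions of $-\Delta u=\mu u$ have the analogous expansion with spherical Bessel functions. Hence
$$u=u(0)+p(u)+O(|X|^{\min(\nu,4)}),\qquad p(u)\in\mathcal P:=\operatorname{span}(x^2,r^2), \tag{2}$$
and $-\Delta p(u)=\mu u(0)$. Caccioppoli's inequality gives the corresponding mean-square bound for the gradient of the remainder. Formula (2) is the rigidity described in §1.

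Let $\mathcal E_\sigma$ be the space with norm
$$\|v\|_\sigma^2=\int_W\big(|\nabla v|^2+|X|^{-2}v^2\big)|X|^{-2\sigma-1}.$$
A function of degree $\alpha$ has finite norm near $0$ when $\alpha>\sigma$, and near infinity when $\alpha<\sigma$. Also $\|v(\rho\,\cdot)\|_\sigma=\rho^\sigma\|v\|_\sigma$.

A *datum* is a functional $R(\varphi)=\int_W(F\cdot\nabla\varphi+F_0\varphi)$, acting on Lipschitz functions compactly supported in $\overline W\setminus\{0\}$. We put
$$\|R\|_\sigma^2=\int_W(|F|^2+|X|^2F_0^2)|X|^{-2\sigma-1}.$$
Write $a_0(v,\varphi)=\int_W\nabla v\cdot\nabla\varphi$. For $Y$ of degree $\alpha$, write $Y^*=|X|^{-2\alpha-1}Y$.

**Lemma 1** (Kondrat'ev [13]). *Work in either the $x$-even class or the symmetric class, and let $\sigma>0$ not be a degree of that class. If $\|R\|_\sigma<\infty$, then $a_0(v,\cdot)=R$ has a unique solution $v=T_\sigma R\in\mathcal E_\sigma$, and $\|v\|_\sigma\le C\|R\|_\sigma$. If $\sigma'>\sigma$ is another such exponent and $\|R\|_{\sigma'}<\infty$, then*
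$$T_\sigma R-T_{\sigma'}R=\sum_{\sigma<\deg Y<\sigma'}c_YR(Y^*)\,Y,\qquad c_Y>0. \tag{3}$$

*Proof.* Expand on $W\cap S^2$, put $t=\log|X|$, multiply by $e^{-\sigma t}$, and take the Fourier transform in $t$. The mode of degree $\alpha$ is divided by $(\alpha-\sigma-i\xi)(\alpha+1+\sigma+i\xi)$, whose modulus is at least $c(1+\alpha^2+\xi^2)$. This gives the first assertion. Variation of constants gives (3), with $c_Y^{-1}=(2\alpha+1)\int_{W\cap S^2}Y^2$. ∎

If $R$ vanishes near $0$ and $\deg Y>\sigma$, then (3) gives
$$[T_\sigma R]_Y=c_YR(Y^*). \tag{4}$$

### 2.3 Bent wedges

Call $H(x,y)$ *admissible* if it is convex, Lipschitz, even in each variable, and zero near the origin. Then $H\ge0$, and
$$K_H=\{s>|y|\cot\omega+H(x,y)\}$$
is convex. The shear $\Phi_H(x,s,y)=(x,s+H,y)$ maps $W$ onto $K_H$ and preserves volume. It pulls the Dirichlet form back to
$$a_H(v,\varphi)=\int_W(\nabla v-v_s\nabla H)\cdot(\nabla\varphi-\varphi_s\nabla H)=a_0(v,\varphi)+\int_WM_H\nabla v\cdot\nabla\varphi .$$
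The matrix $M_H$ vanishes near $0$, and $|M_H|\le3\operatorname{Lip}H$ when $\operatorname{Lip}H\le1$. We write $M_Hv$ for the last term, regarded as a datum.

Fix $2<\sigma_1<\sigma_2<\min(\nu,3)$, and let $\operatorname{Lip}H$ be small. For $\sigma\in\{3/2,\sigma_1,\sigma_2\}$, a Neumann series solves $a_H(v,\cdot)=R$ uniquely in $\mathcal E_\sigma$. The solution operators $T_{\sigma,H}$ are uniformly bounded and depend continuously on $\nabla H\in L^\infty$. By (3), $T_{\sigma_1,H}$ and $T_{\sigma_2,H}$ agree on data with both norms finite.

For $p\in\mathcal P$ define the *model solution*
$$V_{H,p}=p-T_{\sigma_1,H}(M_Hp).$$
For $i=1,2$, it is the unique $V\in p+\mathcal E_{\sigma_i}$ satisfying $a_H(V,\varphi)=-\Delta p\int_W\varphi$. It is symmetric, and $V-p$ is Neumann harmonic near $0$. The model solutions form a two-dimensional space $\mathcal V_H$.

## 3. Controlling the Hessian on an acute edge

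We treat two cases, one for each theorem.

**Lemma 2.** *In each case below there is a convex body $D\subset W$, symmetric in $x$ and in $y$, with $0\in\partial D$ and $\mu_1(D)$ simple, whose first eigenfunction is even in $x$ and odd in $y$.*

* *Case A: $\nu=16/5$.*
* *Case B: some $\nu>2$. Here $D$ is also invariant under a point reflection $\iota(x,s,y)=(-x,2L-s,-y)$, and the eigenfunction is odd under $\iota$.*

*Proof. Case A.* Take $D=W_1\cap\{|x|<\tau s\}$, a truncated cone over a thin spherical domain. By the standard thin-domain limit [6], as $\tau\to0$ the Neumann eigenpairs of this spherical domain converge to those of
$$-(\cos\theta\,\phi')'=\Lambda\cos\theta\,\phi,\qquad\phi'(\pm\omega)=0 .$$
The first positive eigenvalue of this problem is simple and has an odd eigenfunction. Since $\int_{-\omega}^\omega\cos2\nu\theta\cos\theta\,d\theta=2\sin\omega/(4\nu^2-1)$, the test function $\sin\nu\theta$ bounds it by $2\nu^4/(2\nu^2-1)<11$.

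So for small $\tau$ the spherical domain has a simple first positive eigenvalue $\Lambda_1<11$, with an eigenfunction $\phi_1$ of the required parities. The Rayleigh quotient of $|X|\phi_1$ on $D$ is $\frac53(1+\Lambda_1)<20$. The first positive radial eigenvalue is $k^2>20$, where $k=4.493\ldots$ is the first positive root of $\tan k=k$. Separation of variables proves the claim.

*Case B.* Start with the prism $(-\frac12,\frac12)\times Q$, where $Q=\{|s|+|y|<1\}$. Its first eigenspace is spanned by
$$u_1=\sin\tfrac{\pi s}2\cos\tfrac{\pi y}2,\qquad u_2=\cos\tfrac{\pi s}2\sin\tfrac{\pi y}2,$$
which lie in different symmetry classes. Replace $|x|<\frac12$ by $|x|<\frac12(1-\varepsilon s^2)$, which preserves convexity. We have
$$e(u_1,u_1)-e(u_2,u_2)=\tfrac12\Delta(u_1^2-u_2^2)=\tfrac{\pi^2}4(\cos\pi s-\cos\pi y).$$
Apply Hadamard's formula in each symmetry class. The derivative of the eigenvalue of $u_1$, minus that of $u_2$, is a positive multiple of
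$$\int_Qs^2(\cos\pi y-\cos\pi s)=\tfrac12\int_Q(s^2-y^2)(\cos\pi y-\cos\pi s)>0 .$$
Thus for small $\varepsilon>0$ the first eigenvalue is simple, and its eigenfunction has the parities of $u_2$. Stretch the $s$-axis by a factor $L$ slightly larger than $1$ and translate by $L$. The resulting body lies in the wedge with $\cot\omega=L$, so $\nu>2$. ∎

The next lemma uses the invariance of a Neumann boundary under the gradient flow.

**Lemma 3.** *Let $u$ be a first eigenfunction of $\Omega$. Let $\Gamma\subset\partial\Omega$ be smooth and relatively open, and suppose it contains $\partial\Omega\cap\{u\ge c\}$ for some $0<c<\max_{\partial\Omega}u$. Let $G$ solve $-\Delta G=\mu_1G$ near $\Gamma$, with the Neumann condition. If $e(u,G)=0$ on $\Gamma$, then $G$ vanishes in $\Omega$ near some point of $\Gamma$.*

*Proof.* The field $\nabla u$ is tangent to $\Gamma$. So its forward flow preserves the compact set $\partial\Omega\cap\{u\ge c\}$. Along a flow line in this set, $\frac d{dt}G=\mu_1uG$ with $u\ge c$. Since $G$ is bounded there, it must vanish there. Hence $G$ has zero Cauchy data on an open part of $\Gamma$, and unique continuation applies. ∎

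Let $\mathcal G$ be the group generated by $x\mapsto-x$ and, in Case B, by $\iota$. Fix a Euclidean norm on $\mathcal P$.

**Proposition 4.** *After a dilation, there is a continuous family of $\mathcal G$-invariant convex bodies $\Omega_t\subset W$, indexed by a disc $\{t\in\mathcal P:|t|\le c_0\}$, with the following properties. We have $\Omega_t\cap B_3=W_3$, and $\mu_1(\Omega_t)$ is simple. The first eigenfunction $u_t$ is even in $x$ and satisfies $p(u_t)=t$.*

*Proof. Step 1: smoothing away from the edge.* Fix a small $\varepsilon>0$. Shrink $D$ slightly about an interior point of the $s$-axis (the centre, in Case B). Take the convex hull of the shrunken body with $B_\kappa(0)$, and also with $\iota B_\kappa(0)$ in Case B.

The function $s-|y|\cot\omega$ is concave, so the part of the closed hull outside $W$ lies within $O(\kappa)$ of $0$. For small $\kappa$ it therefore lies in $B_\varepsilon$. Approximate the hull by a smooth positively curved body that has the same symmetries and this same property. Intersect it with $W$, and also with $\iota W$ in Case B.

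The resulting body $\Omega_0$ is as close to $D$ as we wish, and it coincides with $W$ near $0$. Let $\Gamma$ be the part of its boundary outside $\overline B_\varepsilon$ and, in Case B, outside $\iota\overline B_\varepsilon$. Then $\Gamma$ is smooth and positively curved.

By continuity, $\mu=\mu_1(\Omega_0)$ is simple and its eigenfunction $u$ has the parities in Lemma 2. The eigenfunction of $D$ vanishes at $0$ and has a positive boundary maximum. So $\Gamma$ satisfies the hypothesis of Lemma 3, provided $\varepsilon$ is small and $\Omega_0$ is close to $D$. Dilate so that $\Omega_0\cap B_3=W_3$. Since $u$ is odd in $y$, we have $p(u)=0$.

*Step 2: moving $p(u)$.* Let $\chi_0\ge0$ be a nonzero smooth radial function supported in a small shell around $0$. Put $q_0=\chi_0$ and $q_2=\chi_0Z_2$. For a local solution $v$, the Bessel expansion shows that $p(v)$ is an invertible linear function of $(\int q_0v,\int q_2v)$, with coefficients smooth in $\mu$. Both integrals vanish for $v=u$.

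Consider $\mathcal G$-invariant deformations with normal velocity $f\in C_c^\infty(\Gamma)$. Small ones preserve convexity and the inclusion in $W$. By the inverse function theorem, it suffices to show that
$$f\mapsto\Big(\int q_0\dot u,\int q_2\dot u\Big)$$
is onto $\mathbb R^2$.

Suppose it is not. Then a nonzero combination $q$ of $q_0$ and $q_2$ annihilates every $\dot u$. In Case B each $\dot u$ is odd under $\iota$, and we replace $q$ by $q-q\circ\iota$. Since $\int qu=0$, we can solve the Neumann problem $(-\Delta-\mu)G=q$ with $\int Gu=0$. By (1),
$$0=\int q\dot u=-\int_\Gamma f\,e(u,G).$$
The function $e(u,G)$ is $\mathcal G$-invariant, so it vanishes on $\Gamma$.

By Lemma 3 and analyticity, $G$ vanishes outside the one or two small balls containing $\operatorname{supp}q$. Green's identity then gives $\int_{W_1}qv=0$ for every Neumann solution of $-\Delta v=\mu v$ in $W_3$. This is false for one of the Bessel solutions of degree $0$ and $2$. ∎

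## 4. Every model solution occurs in a first eigenfunction

Placing a prescribed local solution inside a low eigenfunction is in the spirit of Enciso and Peralta-Salas [5], who vary a Riemannian metric. Here only the convex Euclidean domain can vary.

**Proposition 5.** *There is $\varepsilon_0>0$ with the following property. Let $H$ be admissible with $\operatorname{Lip}H\le\varepsilon_0$, let $V\in\mathcal V_H$, and let $\sigma_1<\gamma<\sigma_2$. For small $\rho>0$ there are $\mathcal G$-invariant convex bodies with simple $\mu_1$, whose first eigenfunctions $u^\rho$ are even in $x$ and satisfy*
$$\rho^{-\gamma}\big(u^\rho(\rho X)-u^\rho(0)\big)\longrightarrow V\circ\Phi_H^{-1}(X)\qquad(\rho\to0)$$
*locally uniformly in $K_H$.*

*Proof.* In Steps 1–3, $H$ is any admissible function with $\operatorname{Lip}H\le\varepsilon_0$. The constants do not depend on $H$. In particular, they do not depend on the size of the neighbourhood where $H$ vanishes.

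Put $\Omega_{t,H}=\Omega_t\cap K_H$, intersected also with $\iota K_H$ in Case B. For small $\varepsilon_0$ this body is uniformly close to $\Omega_t$. So its first eigenvalue $\mu$ is simple, and its eigenfunction $u$, chosen close to $u_t$, is even in $x$. The function $v=u\circ\Phi_H$ is uniformly bounded in $L^\infty(W_2)\cap H^1(W_2)$, and it satisfies $a_H(v,\varphi)=\mu\int v\varphi$ there.

*Step 1: a decomposition.* Let $\chi$ be a radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$. Put $\tilde v=\chi\cdot(v-v(0))$. Then
$$a_H(\tilde v,\varphi)=\mu\int\chi v\varphi+R_0(\varphi),$$
where the commutator datum $R_0$ is supported in $1\le|X|\le2$ and is uniformly bounded. The right side has bounded $3/2$-norm, and $\tilde v\in\mathcal E_{3/2}$ by (2). Hence $\|\tilde v\|_{3/2}\le C$.

Rewrite the equation as $a_H(\tilde v,\varphi)=\mu v(0)\int\varphi+R(\varphi)$, where
$$R(\varphi)=\mu\int\tilde v\varphi-\mu v(0)\int(1-\chi)\varphi+R_0(\varphi).$$
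Since $2<\sigma_2<3$, the bound on $\tilde v$ gives $\|R\|_{\sigma_2}\le C$. Put $z=T_{\sigma_2,H}R$. By (2), $\tilde v-z\in p(u)+\mathcal E_{\sigma_2}$, so $\tilde v-z$ is a model solution. We have shown that
$$v-v(0)=V(t,H)+z\ \text{ on }W_1,\qquad V(t,H)\in\mathcal V_H,\qquad\|z\|_{\sigma_2}\le C. \tag{5}$$

*Step 2: coordinates on $\mathcal V_H$.* Let $\Pi$ be the orthogonal projection of $L^2(W_1)$ onto $\mathcal P$. We claim that $\Pi$ is injective on $\mathcal V_H$ if $\varepsilon_0$ is small.

Let $\mathcal N$ be the sum of the $\mathcal E_{3/2}$-norm over $W_1$ and the $\mathcal E_{\sigma_1}$-norm over $W\setminus W_1$. It is finite on $\mathcal V_H$, and it is dominated by each of the two full norms. For $V=V_{H,p}$, split $M_HV=R'+R''$ by restricting its integrand to $W_1$ and to the complement. Then $z'=T_{3/2}R'+T_{\sigma_1}R''$ satisfies $\mathcal N(z')\le C\varepsilon_0\mathcal N(V)$.

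The function $V+z'-p$ is Neumann harmonic and has finite $\mathcal N$-norm. The only degree between $3/2$ and $\sigma_1$ is $2$, so $V+z'\in\mathcal P$. If $\Pi V=0$, it follows that $V=\Pi z'-z'$. Then $\mathcal N(V)\le C\varepsilon_0\mathcal N(V)$, and so $V=0$.

*Step 3: reaching every small model.* Suppose $t_k\to t$ and $\nabla H_k\to\nabla H$ in $L^\infty$. The corresponding $v_k$ converge uniformly and weakly in $H^1(W_2)$. The $z_k$ are bounded in $\mathcal E_{\sigma_2}$, and every weak limit solves the equation that defines $z$. Therefore $\Pi V(t,H)$ is continuous in $(t,H)$.

Moreover $V(t,0)=p(u_t)=t$. So for small $\varepsilon_0$ we have $|\Pi V(t,H)-t|\le c_0/2$ on the whole disc. Let $V'\in\mathcal V_H$ satisfy $|\Pi V'|\le c_0/2$. Brouwer's theorem gives a fixed point of
$$t\mapsto t-\Pi V(t,H)+\Pi V'.$$
By Step 2, $V(t,H)=V'$ at this point.

*Step 4: rescaling.* Now take $H$ and $V=V_{H,p}$ as in the statement. Put $H_\rho=\rho H(\cdot/\rho)$, which has the same Lipschitz constant as $H$. Put $V^\rho=\rho^\gamma V(\cdot/\rho)\in\mathcal V_{H_\rho}$. Then
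$$\|V^\rho-\rho^{\gamma-2}p\|_{\sigma_1}=O(\rho^{\gamma-\sigma_1}),$$
so $\Pi V^\rho\to0$. By Step 3, $V^\rho=V(t_\rho,H_\rho)$ for some $t_\rho$.

Let $u^\rho$ be the eigenfunction of $\Omega_{t_\rho,H_\rho}$, and let $U^\rho$ be its rescaling in the statement. By (5),
$$U^\rho\circ\Phi_H-V=\rho^{-\gamma}z(\rho\,\cdot)\quad\text{on }W_{1/\rho}.$$
The right side has $\sigma_2$-norm $O(\rho^{\sigma_2-\gamma})$. Thus $U^\rho-V\circ\Phi_H^{-1}\to0$ in $L^2_{\rm loc}(K_H)$. Since $\mu u^\rho(0)=-\rho^{\gamma-2}\Delta p$, the Laplacian of this difference is $-\rho^2\mu U^\rho$, which also tends to zero in $L^2_{\rm loc}$. Interior estimates give locally uniform convergence. ∎

## 5. The models

Take $H=g(y)+\delta h(x,y)$ with $g$ and $h$ admissible. The definition of $a_H$ gives $a_H(-x^2,\varphi)=2\int\varphi-\delta L_h(\varphi)$, where
$$L_h(\varphi)=-2\int_Wxh_x\varphi_s=2\int_{\mathbb R^2}xh_x\,\varphi(x,|y|\cot\omega,y)\,dx\,dy .$$
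This datum measures the failure of the bent faces to be invariant under the gradient flow of $-x^2$. It vanishes near $0$ and has finite $\sigma$-norm for every $\sigma>2$. We obtain
$$V_{H,-x^2}=-x^2+\delta\,T_{\sigma_1,H}L_h. \tag{6}$$

Put $m_n(R)=c_{Z_n}R(Z_n^*)$ for $n=4,6$. Convexity forces $xh_x\ge0$, but this does not restrict these two coefficients.

**Lemma 6.** *As $h$ ranges over the admissible functions, $(m_4(L_h),m_6(L_h))$ takes every value in $\mathbb R^2$.*

*Proof.* The vectors $(L_h(Z_4^*),L_h(Z_6^*))$ form a convex cone $\mathcal C$. It suffices to show that $\mathcal C$ is dense.

Let $b(y)>0$ be smooth and even, and constant near $0$ and near infinity. Choose an admissible $\psi(y)$ with $\psi''\ge|b''|$. Then
$$h=(|x|-b(y))_++\psi(y)=\max(|x|+\psi-b,\ \psi)$$
is admissible, and $\psi$ does not affect $L_h$. (De Dios Pont [4] restores convexity in a similar way.) We have
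$$L_h(Z_n^*)=4\int_{\mathbb R}k_n\big(b(y),|y|/\sin\omega\big)\,dy,\qquad k_n(x,r)=\int_x^\infty\xi Z_n^*(\xi,r)\,d\xi .$$
Use $\partial_xZ_{n-1}^*=-nZ_n^*$, with $Z_n$ defined by the same formula for odd $n$, and integrate by parts. With $c=x/|X|$ this gives
$$k_4=\frac{15c^4-6c^2-1}{24\,|X|^3},\qquad k_6=\frac{105c^6-105c^4+15c^2+1}{80\,|X|^5}.$$

Fix $x_0,r_0>0$. Let $b\ge x_0$ equal $x_0$ on short intervals around $\pm r_0\sin\omega$, and let $b\to\infty$ elsewhere. Dominated convergence, followed by shrinking the intervals, shows that $(k_4,k_6)(x_0,r_0)\in\overline{\mathcal C}$.

Both numerators change sign on $0<c<1$. They are positive at $c=1$; the first is negative at $c=0$, and the second at $c^2=\frac12$. Letting $|X|\to\infty$ and $|X|\to0$ along rays shows that $\overline{\mathcal C}$ contains $(\pm1,0)$ and $(0,\pm1)$. ∎

In contrast, $\Psi^*<0$ on the faces, so (4) gives
$$[T_{\sigma_1}L_h]_\Psi<0\qquad\text{whenever }h_x\not\equiv0. \tag{7}$$
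To first order, then, convex bends make the faces warmer than the bisector. A second bend at a much smaller scale reverses this sign.

**Lemma 7.** *Let $\nu=16/5$. There are admissible $g(y)$ and $h$, with $\operatorname{Lip}g$ arbitrarily small, such that $w=T_{\sigma_1,g}L_h$ satisfies $[w]_{Z_4}<0$ and $[w]_\Psi>0$.*

*Proof.* Work in the symmetric class. Put $N=2\nu=32/5$ and $\sigma=31/5$. The only degrees between $\sigma_1$ and $\sigma$ are $4$ and $6$. Write $\|\cdot\|_*=\|\cdot\|_{\sigma_1}+\|\cdot\|_\sigma$, so that $|m_n(R)|\le C\|R\|_*$. For small $\ell>0$ take
$$g=\eta\,(|y|-\ell)_+,\qquad\eta=\ell^{3/10}.$$
Then $M=M_g$ is $O(\eta)$ and is supported in $|y|\ge\ell$. The constants below do not depend on $\ell$.

*Step 1: prescribing the coefficients of $Z_4$ and $Z_6$.* By Lemma 6, choose admissible $h_4^\pm$ and $h_6^\pm$ whose data have $(m_4,m_6)$ equal to $(\pm1,0)$ and $(0,\pm1)$ respectively. For a datum $R$ put
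$$\hat h(R)=m_4(R)h_4^++m_6(R)h_6^+,\qquad SR=T_{\sigma_1}(R-L_{\hat h(R)}).$$
By (3), replacing $T_{\sigma_1}$ by $T_\sigma$ does not change $SR$. Hence $\|SR\|_*\le C\|R\|_*$.

For $\alpha\ge0$ put $h^\alpha=h_4^++(1+\alpha)h_4^-+h_6^++2h_6^-$. By (3),
$$w^\alpha:=T_{\sigma_1}L_{h^\alpha}=-\alpha Z_4-Z_6+T_\sigma L_{h^\alpha}. \tag{8}$$
For small $\eta$, the equation $z=-SM(w^\alpha+z)$ has a unique solution with $\|z\|_*<\infty$, by contraction. Then $w=w^\alpha+z\in\mathcal E_{\sigma_1}$ satisfies
$$a_g(w,\cdot)=L_h,\qquad h=h^\alpha+\hat h(Mw),\qquad[w]_{Z_4}=-\alpha .$$
For fixed $\ell$, both $w$ and $h$ depend affinely on $\alpha$. So it suffices to prove two things for $\alpha=0$ and small $\ell$: the four coefficients of $h$ are positive, and $[w]_\Psi>0$. We then take $\alpha>0$ small.

Let $\alpha=0$. Use (8) on $\ell<|X|<1$ and the $\sigma_1$-bound on $|X|>1$. This gives
$$\|Mw^0\|_*\le C\eta\ell^{6-\sigma}=C\ell^{1/10}.$$
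Therefore $\|z\|_*+\|Mw\|_*\le C\ell^{1/10}$. The coefficients of $h$ tend to those of $h^0$, so they are positive. Also $\|w+Z_6\|_\sigma\le C$.

*Step 2: the coefficient of $\Psi$.* By (4),
$$c_\Psi^{-1}[w]_\Psi=L_h(\Psi^*)-\int_WM\nabla(w+Z_6)\cdot\nabla\Psi^*+\int_WM\nabla Z_6\cdot\nabla\Psi^* .$$
The first term is $O(1)$. By Cauchy–Schwarz, the second is $O(\eta\ell^{\sigma-N})=O(\ell^{1/10})$.

For the third term, write $Z=Z_6$ and consider the vector field
$$E=Z_s\nabla\Psi^*+\Psi^*_s\nabla Z-(\nabla Z\cdot\nabla\Psi^*)\,\mathbf e_s .$$
It is divergence free because $Z$ and $\Psi^*$ are harmonic. By the definition of $a_g$, the third term equals
$$-\int_WE\cdot\nabla g+O(\eta^2\ell^{6-N}).$$
Apply the divergence theorem. The function $g$ vanishes near the edge, and the flux through a sphere of large radius $R$ is $O(R^{6-N})\to0$. Both $Z$ and $\Psi^*$ satisfy the Neumann condition. We obtain
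$$\int_WE\cdot\nabla g=\int_{\mathbb R}g(y)\,J(|y|/\sin\omega)\,dy,\qquad J(r)=\int_{\mathbb R}(Z_x\Psi^*_x+Z_r\Psi^*_r)\,dx .$$
Here $\Psi^*$ is evaluated on a face, where $\Psi^*=-r^N(x^2+r^2)^{-N-1/2}$.

Integrate by parts in $x$ and use $-Z_{xx}=Z_{rr}+Z_r/r$. By homogeneity,
$$J(r)=\frac1r\,\partial_r\Big(r\int_{\mathbb R}Z_r\Psi^*\,dx\Big)=(6-N)A\,r^{4-N},$$
where
$$A=\frac{15}8\int_{\mathbb R}\frac{8x^4-12x^2+1}{(1+x^2)^{N+1/2}}\,dx .$$
The probability density proportional to $(1+x^2)^{-N-1/2}$ has second moment $\frac1{2(N-1)}$ and fourth moment $\frac3{4(N-1)(N-2)}$. So $A$ is a positive multiple of
$$\frac6{(N-1)(N-2)}-\frac6{N-1}+1=\frac{(N-4)(N-5)}{(N-1)(N-2)}>0 .$$
Since $N>6$, we have $J<0$. Hence $-\int_WE\cdot\nabla g=c\,\eta\ell^{6-N}=c\,\ell^{-1/10}$ with $c>0$. All the other terms are bounded, so $[w]_\Psi\to+\infty$ as $\ell\to0$. ∎

**Proposition 8.** *There are an admissible $H$ with $\operatorname{Lip}H\le\varepsilon_0$, a model $V\in\mathcal V_H$, and a set $W_R$ on which $\Phi_H$ is the identity, such that:*

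* *in Case A, $V$ has a robust maximum in $W_R$;*
* *in Case B, the restriction of $V$ to the planar sector $W_R\cap\{x=0\}$ has a robust minimum.*

*Proof.* In Case A take $g$ and $h$ from Lemma 7. In Case B take $g=0$ and, by Lemma 6, an $h$ with $m_4(L_h)>0$. Put $H=g+\delta h$ and
$$V_\beta=V_{H,-x^2+\beta r^2},\qquad a=[V_0+x^2]_{Z_4},\qquad\kappa=[V_0+x^2]_\Psi .$$
By (6), $(V_0+x^2)/\delta\to T_{\sigma_1,g}L_h$ in $\mathcal E_{\sigma_1}$ as $\delta\to0$. The coefficients converge too, since they are integrals over a fixed small shell on which $H=0$.

Fix a small $\delta>0$. In Case A we have $a<0<\kappa$. In Case B we have $\kappa<0<a$, by (4) and (7).

In the coordinates $(x,r,\theta)$, the expansion at $0$ gives, uniformly for $|\beta|\le1$,
$$V_\beta=-x^2+\beta r^2+(a+O(\beta))Z_4+o(|X|^4),\qquad\partial_x^2V_\beta=-2+o(1), \tag{9}$$
$$V_\beta(0,r,0)-V_\beta(0,r,\pm\omega)=2(\kappa+O(\beta))\,r^{2\nu}+O(r^{2\nu+2}). \tag{10}$$

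*Case A.* Choose $R$ so small that $H=0$ on $\overline W_R$ and that, for all small $|\beta|$:

* $V_0\le-\frac12x^2+\frac a4r^4$ on $\overline W_R$;
* $V_\beta$ is strictly concave in $x$ on $\overline W_R$;
* the difference (10) is positive for $0<r\le R$.

Take $\beta>0$ so small that $V_\beta<0$ on $|X|=R$. By (9), the maximum of $V_\beta$ over $\overline W_R$ is positive. So it is attained neither on $|X|=R$ nor at $0$. By evenness and concavity it is attained only where $x=0$. By (10) it is not attained on a face. The set of maximum points is therefore a compact subset of the open set $W_R$, which gives a robust maximum.

*Case B.* Apply the same argument to $-V_\beta$ on the sector $\{x=0\}$, with $\beta<0$ small. ∎

## 6. Proofs of the theorems

**Theorem B.** Propositions 5 and 8 give a centrally symmetric convex body in $\mathbb R^3$, symmetric in $x$, with simple $\mu_1$. Its first eigenfunction is even in $x$, and the restriction of this eigenfunction to $\{x=0\}$ has a robust minimum.

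If $d>3$, take the product with a small centred cube in $\mathbb R^{d-3}$. This leaves the first eigenfunction unchanged and $\mu_1$ simple. Now approximate by a smooth positively curved body that is centrally symmetric and is symmetric in $x$ and in each new variable.

By continuity, the new eigenfunction is even in these $d-2$ variables. Its restriction to the plane where they vanish still has an interior local minimum. The full gradient vanishes at that point. ∎

**Theorem A.** Propositions 5 and 8, followed by smooth approximation, give a smooth positively curved body in $\mathbb R^3$ with simple $\mu_1$ and a robust maximum. It remains to raise the dimension and to make the maximum nondegenerate.

*Raising the dimension.* Let $\Omega\subset\mathbb R^d$ be such a body, with eigenpair $(\mu,u)$ and a robust maximum in $U$. Write $\Omega=\{\varrho<0\}$, where $\varrho$ is smooth with positive definite Hessian. Choose $\tau$ with $(\pi/2\tau)^2>\mu$. For smooth $F>0$ put
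$$\Omega^\varepsilon=\{(X,\zeta):|\zeta|<\tau,\ \varrho(X)+\varepsilon F(X)\zeta^2<0\}.$$
For small $\varepsilon>0$ the defining function has positive definite Hessian. Indeed, its $\zeta\zeta$ entry is $2\varepsilon F$ and its mixed entries are $O(\varepsilon)$. So $\Omega^\varepsilon$ is convex. Its first eigenvalue is simple, and up to normalisation its eigenfunction is $u+\varepsilon\dot u+o(\varepsilon)$, uniformly on $\overline U\times[-\tau,\tau]$.

The normal velocity of the lateral boundary is $-f\zeta^2$, where $f=F/|\nabla\varrho|$. Expand (1) in the functions $\cos(j\pi\zeta/\tau)$. For $X\in\overline U$ this gives
$$\dot u(X,0)-\dot u(X,\pm\tau)=-\int_{\partial\Omega}f\,e(u,G_X),\qquad G_X=\sum_{j\text{ odd}}\frac{8\tau^2}{\pi^2j^2}\,G_j(X,\cdot).$$
Here $G_j>0$ is the Neumann Green function of $-\Delta+(j\pi/\tau)^2-\mu$ on $\Omega$. The series converges in $C^1$ away from the diagonal.

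At a maximum point of $u|_{\partial\Omega}$ we have $\nabla u=0$ and $u>0$. There $-e(u,G_X)=\mu uG_X>0$, uniformly for $X\in\overline U$. Choose $f>0$ concentrated near that point. For small $\varepsilon$, the eigenfunction is then larger at $(X,0)$ than at $(X,\pm\tau)$ for every $X\in\overline U$.

Its maximum over $\overline U\times[-\tau,\tau]$ is thus attained neither at $\zeta=\pm\tau$ nor over $\partial U$. So it has a robust maximum. Smooth the body and use induction on $d$.

*Nondegeneracy.* We use a transversality argument of Uhlenbeck's type [15]. Let $X_0\in\overline U$ be a critical point. We claim that $f\mapsto\nabla\dot u(X_0)$ maps $C^\infty(\partial\Omega)$ onto $\mathbb R^d$.

Otherwise some distribution $q=\xi\cdot\nabla\delta_{X_0}$, with $\xi\ne0$, annihilates every $\dot u$. It also annihilates $u$. Solve the Neumann problem $(-\Delta-\mu)G=q$ with $\int Gu=0$. By (1), $e(u,G)=0$ on $\partial\Omega$. By Lemma 3 and analyticity, $G$ is supported at $X_0$. Then $(-\Delta-\mu)G$ is either zero or of order at least two, a contradiction.

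By compactness, there is a finite-dimensional family of small deformations for which $0$ is a regular value of $(t,X)\mapsto\nabla u_t(X)$, with $X\in U$. By Sard's theorem, there are arbitrarily small $t$ for which all critical points of $u_t$ in $U$ are nondegenerate. Positive curvature, simplicity of $\mu_1$ and the robust maximum all persist. This gives a nondegenerate interior local maximum. ∎

By continuity, every convex body sufficiently close to one of these in Hausdorff distance also has a first eigenfunction with an interior local maximum. In particular, there are convex polyhedra in $\mathbb R^3$ with this property.

## References

1. R. Atar, K. Burdzy, *A starlike 3-dimensional counterexample to the hot spots conjecture*, arXiv:2610.19908.
2. R. Band, G. Cox, S. K. Egger, *Defining the spectral position of a Neumann domain*, arXiv:2009.14564.
3. K. Burdzy, W. Werner, *A counterexample to the "hot spots" conjecture*, Ann. of Math. 149 (1999).
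4. J. de Dios Pont, *Convex sets can have interior hot spots*, arXiv:2412.06344.
5. A. Enciso, D. Peralta-Salas, *Eigenfunctions with prescribed nodal sets*, J. Differential Geom. 101 (2015).
6. J. K. Hale, G. Raugel, *Reaction-diffusion equation on thin domains*, J. Math. Pures Appl. 71 (1992).
7. A. Henrot, M. Pierre, *Shape Variation and Optimization*, EMS, 2018.
8. D. Jerison, *The two hyperplane conjecture*, arXiv:1809.10759.
9. D. Jerison, N. Nadirashvili, *The "hot spots" conjecture for domains with two axes of symmetry*, J. Amer. Math. Soc. 13 (2000).
10. C. Judge, S. Mondal, *Euclidean triangles have no hot spots*, Ann. of Math. 191 (2020); erratum, 195 (2022).
11. B. Kawohl, *Rearrangements and Convexity of Level Sets in PDE*, Lecture Notes in Math. 1150, Springer, 1985.
12. J. B. Kennedy, J. Rohleder, *On the hot spots conjecture in higher dimensions*, 2024.
13. V. A. Kondrat'ev, *Boundary value problems for elliptic equations in domains with conical or angular points*, Trudy Moskov. Mat. Obshch. 16 (1967).
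14. OpenAI, *Strict hot spots and absence of interior critical points on smooth simply connected planar domains*, preprint, 24 September 2026.
15. K. Uhlenbeck, *Generic properties of eigenfunctions*, Amer. J. Math. 98 (1976).
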